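\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\allowdisplaybreaks

\begin{document}
\title{Boundedness and Decay of Finite-Energy Inviscid Limits of the
One-Dimensional Compressible Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vanishing viscosity limit of the one-dimensional
isentropic Navier-Stokes equations with constant physical viscosity,
for every $\gamma>1$. The limiting data have finite energy relative to
a constant state, and may be large, unbounded and contain vacuum.
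Under a mild condition on the approximation of the data, we prove that
the limit is bounded at every positive time. More precisely, if $E$
bounds the energy, both Riemann invariants exceed their far-field value
by at most $C\max\{E/t,(E/t)^{1/3}\}$, where $C$ depends only on
$\gamma$. Both powers occur in Euler flows. The proof replaces the
missing invariant regions by a differential inequality for an auxiliary
density, and makes this inequality improve in time by using the
accumulated energy as a weight.\\
\textbf{Keywords:} Compressible Navier-Stokes equations; isentropic
Euler equations; inviscid limit; finite energy; smoothing effect;
decay rate
\end{abstract}

\section{Introduction.}
We consider the motion of a viscous isentropic gas on the line,
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2+P(\rho))_x=\ep u_{xx},
\end{array}\right.
\end{equation}
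with the initial data $(\rho_0^\ep,u_0^\ep)$ and the far-field state
$(\rho,u)=(1,0)$. Here $\rho$ is the density, $u$ the velocity,
$\ep>0$ the viscosity, and $P(\rho)=\rho^\gamma/\gamma$ with
$\gamma>1$. For $\ep=0$ and $m=\rho u$ we get the Euler equations
\begin{equation}\label{Euler}
\rho_t+m_x=0,\qquad m_t+\big(m^2/\rho+P(\rho)\big)_x=0 .
\end{equation}
Their Riemann invariants are $\varphi(\rho)\pm u$, where
$$
\theta=\frac{\gamma-1}{2},\qquad \ell=\frac1\theta,\qquad
\varphi(\rho)=\ell\rho^\theta .
$$
The relative energy and the effective velocity are
$$
\mathcal E[\rho,u]=\int_\R\Big(\frac12\rho u^2+e(\rho)\Big)dx,\quad
e(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)},\qquad
v=u+\ep\frac{\rho_x}{\rho^2}.
$$

If both equations in (\ref{Euler}) are given the same artificial
viscosity, the regions $\{|u|+\varphi(\rho)\le M\}$ are invariant
\cite{CCS}. The theory of bounded entropy solutions
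\cite{DiPerna,LPT,LPS} rests on this fact. The physical viscosity in
(\ref{NS}) does not preserve these regions. Chen and Perepelitsa
\cite{CP} nevertheless proved that solutions of (\ref{NS}) converge to
a finite-energy solution of (\ref{Euler}). Their estimates are of
integral type, and they leave open whether this physical limit is
bounded. We show that it is bounded for all $t>0$, even if the limiting
data are not, and that the bound depends on $E/t$ and $\gamma$ alone.

There are two difficulties. We need a substitute for the invariant
regions, and we need a mechanism that shrinks them. For the first, we
introduce an auxiliary density $r=\exp(2\beta)$ and set
\begin{equation}\label{defN}
s=r^\theta,\quad S=rs,\quad
W=\frac S\gamma+(\ell+1)\frac{P(\rho)}{s},\quad
N=\rho(M+u)+\ep\beta_x-W .
\end{equation}
We say that the solution is \emph{$M$-confined} at time $t$ if $N\ge0$
on $\R$ for some bounded $\beta\in C^1(\R)$. The minimum of $W$ over
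$r$ is $\rho\varphi(\rho)$, so this is a nonlocal version of
$\varphi(\rho)-u\le M$. It turns out to be preserved by (\ref{NS}). For
the second difficulty, we let $M$ depend on the energy to the left of
$x$. A characteristic carrying a large Riemann invariant overtakes
energy at a definite rate, and so it cannot last long. With
$$
g(\delta)=\min\{\delta,\delta^3\},
$$
this leads to \textbf{Claim 1} of Section \ref{sec5}: an
$(\ell+\delta)$-confined solution becomes $(\ell+\delta/2)$-confined
within a time $CE/g(\delta)$.

Let us recall some related works. For scalar laws, sup-norm estimates
in terms of an integral norm of the data go back to Lax \cite{Lax}; see
Serre-Silvestre \cite{SS} for several dimensions. For $2\times2$
systems, Glimm-Lax \cite{GL} proved smoothing and decay for data of
small oscillation. Golding \cite{Golding} used De Giorgi's method to
study the regularity of bounded entropy solutions of (\ref{Euler}) with
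$\gamma=3$. Finite-energy solutions were constructed by
LeFloch-Westdickenberg \cite{LW}. Chen-Kang-Vasseur \cite{CKV} obtained
small $BV$ solutions as limits of Navier-Stokes flows. Arguments that
need the full family of entropy inequalities do not apply directly to
the solutions of \cite{CP}, for which only the energy inequality is
established there. Two of our ingredients are classical. The effective
velocity and its energy come from Kanel' \cite{Kanel} (see also
\cite{BD}), and the entropy flux across a characteristic is a standard
tool for $BV$ solutions, see Dafermos \cite[Chapter XII]{Daf}.

Our assumptions on the data are as follows.
\begin{description}
\item[(A1)] $(\rho_0^\ep-1,u_0^\ep)\in H^k(\R)$ for all $k$,
$\inf\rho_0^\ep>0$, and there is $E>0$ independent of $\ep$ with
$\mathcal E[\rho_0^\ep,u_0^\ep]\le E$ and
$\mathcal E[\rho_0^\ep,v_0^\ep]\le E$.
\item[(A2)] For small $\ep$ we have
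$|u_0^\ep|+|v_0^\ep|+\varphi(\rho_0^\ep)\le\ep^{-a}$, where
$$
0<a<\min\Big\{\frac15,\ \frac1{\gamma+1},\
\frac{\gamma-1}{\gamma+1}\Big\}.
$$
\end{description}
The energy bounds in (A1) are those of \cite{CP}. Condition (A2) says
that the data are not regularized too sharply. Under (A1), the system
(\ref{NS}) has a global smooth solution $(\rho^\ep,u^\ep)$ with
$(\rho^\ep-1,u^\ep)\in C([0,\infty);H^k)$ for all $k$, and $\rho^\ep$
is bounded away from zero on finite time intervals \cite{Kanel,Hoff}.

\begin{defn}
A pair $(\rho,m)$ is an \emph{inviscid limit} if
$(\rho^\ep,\rho^\ep u^\ep)\to(\rho,m)$ in the sense of distributions on
$\R\times(0,\infty)$ along some sequence $\ep\to0$.
\end{defn}

Our main results are the following.

\begin{thm}\label{thm1}
There is a constant $C_0$, depending only on $\gamma$, with the
following property. Assume (A1)-(A2) and let $\delta>0$. If
$\ep\le\ep_0(\gamma,a,E,\delta)$ and $t\ge C_0E/g(\delta)$, then every
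bounded interval $J$ satisfies
\begin{equation}\label{main1}
\Big|\int_J\rho^\ep u^\ep dx\Big|+\int_J\rho^\ep\varphi(\rho^\ep)dx
\le(\varphi(1)+\delta)\int_J\rho^\ep dx
+C(\gamma,E)\,\ep\log\frac1\ep .
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
Under (A1)-(A2), every inviscid limit satisfies $m=0$ a.e.\ on
$\{\rho=0\}$, and with $u=m/\rho$,
\begin{equation}\label{main2}
|u|+\varphi(\rho)\le\varphi(1)
+\max\Big\{\frac{C_0E}{t},\Big(\frac{C_0E}{t}\Big)^{1/3}\Big\}
\quad\textrm{a.e.\ on }\{\rho>0\}.
\end{equation}
In particular, $\rho$ and $u$ are bounded on $\{t\ge t_0\}$ for every
$t_0>0$, and $\rho\le1+C(\gamma)(E/t)^{1/3}$ for $t\ge E$.
\end{thm}

\begin{cor}\label{cor}
Let $\rho_0\ge0$, $\rho_0u_0\in L^1(\R)$ and
$0<\mathcal E[\rho_0,u_0]<\infty$. Then (\ref{Euler}) has a
finite-energy entropy solution in the sense of \cite{CP} with the data
$(\rho_0,\rho_0u_0)$, which is an almost everywhere limit of solutions
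of (\ref{NS}) and satisfies (\ref{main2}) with
$E=2\mathcal E[\rho_0,u_0]$.
\end{cor}

\begin{rem}
Both powers in (\ref{main2}) occur in Euler flows. A simple wave of
width $1$ and small amplitude $\delta$ has energy of order $\delta^2$
and keeps its amplitude up to a time of order $1/\delta$, when
$E/t\sim\delta^3$. On the other hand, a vacuum gap of length of order
$1$ has bounded energy, and a cloud of mass $U^{-2}$ can fly through it
with speed $U\gg1$ up to a time of order $1/U$.
\end{rem}

\begin{rem}
For $\ep>0$, (\ref{main1}) controls averages over masses much larger
than $\ep\log(1/\ep)$; it is not a pointwise bound. We give no lower
bound for the limit density, and we do not know whether (A2) can be
dropped.
\end{rem}

From now on we omit the superscript $\ep$ and write
$$
D=\partial_t+u\partial_x,\qquad \lambda=\gamma+1,\qquad
\Gamma=\log\frac1\ep,\qquad P=P(\rho),\qquad \bar P=P(1).
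$$
The constants $c,C>0$ depend only on $\gamma$, and $c_E,C_E>0$ may also
depend on $E$.

In Section \ref{sec2} we derive the equation for $N$. Section
\ref{sec3} contains the \textit{a priori} estimates. In Section
\ref{sec4} we prove the pointwise inequality behind Claim 1. Theorem
\ref{thm1} is proved in Section \ref{sec5}, and the inviscid limit is
treated in Section \ref{sec6}.

\section{The auxiliary density}\label{sec2}
Let $h(\rho)=\rho^{\gamma-1}/(\gamma-1)$. We use the notation
\begin{gather*}
[P]=P(\rho)-P(r),\qquad [h]=h(\rho)-h(r),\qquad L=\log\frac\rho r,\\
n=\max\{\rho,r\},\qquad d=\frac{|\rho-r|}{n},\qquad
R=\frac{n^{2\gamma}}{s},\qquad Q_0=\frac{[P]^2-\rho r[h]^2}{s}.
\end{gather*}
Note that $S=\exp(\lambda\beta)$, $s=\exp((\gamma-1)\beta)$,
$P(r)=Ss/\gamma$, $\gamma\ell=\ell+2$ and
$(\ell+1)(\gamma-1)=\lambda$.

\begin{lem}\label{lem21}
As a function of $(\rho,\beta)$, $W$ satisfies
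\begin{equation}\label{Wid}
W_\beta=-\frac{\lambda[P]}{s},\quad W-\rho W_\rho-W_\beta=-S,\quad
W=\ell\rho s+\frac{2\rho[h]-[P]}{s}.
\end{equation}
Moreover,
\begin{equation}\label{Q0}
W\ge\rho\varphi(\rho),\qquad Q_0\ge c\,d^4R .
\end{equation}
\end{lem}
\begin{proof}
The identities follow by substitution. By the first one, $W$ is
smallest at $r=\rho$, where the third gives $W=\rho\varphi(\rho)$.
Next,
$$
[P]^2-\rho r[h]^2=4(\rho r)^\gamma
\left(\frac{\sinh^2(\gamma L/2)}{\gamma^2}
-\frac{\sinh^2((\gamma-1)L/2)}{(\gamma-1)^2}\right).
$$
Thus $Q_0/R$ is a continuous function of $L$. It is positive for
$L\neq0$, has a zero of order exactly four at $L=0$, and tends to
$\gamma^{-2}$ as $|L|\to\infty$. This proves (\ref{Q0}).
\end{proof}

Let $M=M(x,t)$ be of class $C^1$, and put
$$
\xi=M+u-\ell s,\qquad y=\xi-\frac{[h]}s,\qquad Q=\rho Sy^2+Q_0\ge0 .
$$
We evolve $\beta$ along the particle paths by
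\begin{equation}\label{ode}
\ep D(\beta-\log\rho)=[P]-S\xi+\ep\kappa K .
\end{equation}
Here $\kappa\ge0$ is a constant, and the corrector $K=K(x,t,\beta)$ is
a $C^1$ function such that $K$ and $K_\beta$ are bounded when $t$ and
$\beta$ are. For a bounded $C^1$ initial value, (\ref{ode}) has a local
$C^1$ solution, which continues as long as $\beta$ stays bounded. Its
derivative $\beta_x$ is differentiable along the particle paths, and
$(D+u_x)\beta_x=(D\beta)_x$. Below, $\partial_xK$ is the total
derivative of $K(x,t,\beta(x,t))$.

\begin{lem}\label{lem22}
If $\beta$ solves (\ref{ode}), then
\begin{equation}\label{Neq}
(D+u_x)N+\frac\lambda\ep S\xi N=\frac\lambda\ep Q+\rho DM-SM_x
+\kappa\Big(\ep\partial_xK+\frac{\lambda[P]}{s}K\Big).
\end{equation}
\end{lem}
\begin{proof}
Since $D\log\rho=-u_x$, we have
$\ep D\beta=-\ep u_x+[P]-S\xi+\ep\kappa K$. Also
$\partial_x(P(r)+S\xi)=S(M_x+u_x)+\lambda S\xi\beta_x$. From (\ref{NS})
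and (\ref{Wid}) we obtain
\begin{align*}
(D+u_x)\big(\rho(M+u)\big)&=\rho DM+\ep u_{xx}-P_x,\\
(D+u_x)(\ep\beta_x)&=-\ep u_{xx}+P_x-S(M_x+u_x)-\lambda S\xi\beta_x
+\ep\kappa\partial_xK,\\
-(D+u_x)W&=Su_x+\frac{\lambda[P]}{\ep s}\big([P]-S\xi+\ep\kappa K\big).
\end{align*}
In the sum, the terms with $u_{xx}$, $P_x$ and $u_x$ cancel. By
(\ref{defN}) and (\ref{Wid}),
$\ep\beta_x=N-\rho\xi+(2\rho[h]-[P])/s$. Hence
$$
-S\xi\,\ep\beta_x+\frac{[P]}s\big([P]-S\xi\big)
=-S\xi N+\rho S\xi^2-2\rho r\xi[h]+\frac{[P]^2}{s}=-S\xi N+Q,
$$
which gives (\ref{Neq}).
\end{proof}

\section{\textit{A priori} estimates}\label{sec3}
We define
$$
\eta=\frac12\rho v^2+e(\rho),\qquad
\Theta(x,t)=\int_{-\infty}^x\eta(x',t)\,dx' .
$$
We use $v$ here because the flux of $\eta$ does not contain $u_x$.

\begin{lem}\label{lem31}
Under (A1), for $\ep\le1$ we have
\begin{gather}
\mathcal E[\rho,u](t)+\ep\int_0^t\|u_x\|_{L^2}^2dt'\le E,\label{en}\\
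0\le\Theta\le E,\qquad D\Theta\le-u(P-\bar P),\label{Th}\\
\rho\ge c_E\ep^2,\qquad
\|u\|_{L^\infty}^2\le C_E(1+\|u_x\|_{L^2}^2).\label{crude}
\end{gather}
\end{lem}
\begin{proof}
(\ref{en}) is the energy identity. From (\ref{NS}) we get
$\rho Dv=-P_x$. Since $\rho e'-e=P-\bar P$, it follows that
$$
\eta_t+\big(u\eta+u(P-\bar P)\big)_x=-\ep P'(\rho)\rho_x^2/\rho^2\le0,
$$
and integration gives (\ref{Th}).

The set $\{\rho\le1/2\}$ has measure at most $E/e(1/2)$. So every
interval of length $1+E/e(1/2)$ contains a point where $\rho\ge1/2$ and
$u^2\le4E$. Moreover,
\begin{equation}\label{vu}
4\ep^2\|(\rho^{-1/2})_x\|_{L^2}^2=\int_\R\rho(v-u)^2dx\le8E .
\end{equation}
Now (\ref{crude}) follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{lem}\label{lem32}
Assume (A1), and let $\ep$ be small in terms of $\gamma$ and $E$.
Suppose that, at some time, $0\le M\le1/\ep$ and $N\ge0$ on $\R$. Then
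$|\beta|\le C_E\Gamma$ at that time.
\end{lem}
\begin{proof}
If $|J|\le2$, (\ref{en}) gives $\int_J\rho\,dx\le C_E|J|^{1-1/\gamma}$
and $\int_J\rho|u|dx\le(2E\int_J\rho\,dx)^{1/2}$. Thus there is
$p=p(\gamma)$ such that $\int_J\rho|M+u|dx\le\ep$ whenever
$|J|\le\ep^p$. Fix $x_0$ and let
$\tilde\beta=\beta+\ep^{-1}\int_{x_0}^x\rho(M+u)dx'$. For
$|x-x_0|\le\ep^p$ we have $|\tilde\beta-\beta|\le1$, and by
(\ref{crude}),
$$
\ep\tilde\beta_x\ge W\ge c\exp(\lambda\tilde\beta)
+c_E\ep^{2\gamma}\exp(-(\gamma-1)\tilde\beta).
$$
Integrate $\partial_x\exp(-\lambda\tilde\beta)$ over $[x_0,x_0+\ep^p]$
and $\partial_x\exp((\gamma-1)\tilde\beta)$ over $[x_0-\ep^p,x_0]$.
This yields $1/S(x_0)\ge c\ep^{p-1}$ and
$s(x_0)\ge c_E\ep^{p+2\gamma-1}$.
\end{proof}

\begin{lem}\label{lem33}
Assume (A1), and let $\ep$ be as in Lemma \ref{lem32}. Let
$0\le M\le1/\ep$ on $\R\times[t_0,t_1]$. Suppose that every solution of
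(\ref{ode}) satisfies $DN\ge\alpha N$ with some continuous function
$\alpha$. If $\beta(\cdot,t_0)$ is bounded and $C^1$, and
$N(\cdot,t_0)\ge0$, then $\beta$ exists and is bounded on $[t_0,t_1]$,
and $N\ge0$ there.

In particular, for a constant $M\in[0,1/\ep]$, a solution which is
$M$-confined at one time remains so at all later times.
\end{lem}
\begin{proof}
Gronwall's inequality on each particle path gives $N\ge0$ as long as
$\beta$ exists. Then Lemma \ref{lem32} bounds $\beta$, so it continues
up to $t_1$. For the last statement, take $\kappa=0$ in (\ref{Neq}) and
use $Q\ge0$.
\end{proof}

The next lemma controls the energy flux at points of very large Mach
number.

\begin{lem}\label{lem34}
Assume (A1), $\ep\le1$ and $H\ge\max\{1,8E/\ep\}$. At every point where
$|u|\ge H\rho^\theta$, we have
$$
|u|P\le\frac{C_E}{H}\big(1+\|u_x\|_{L^2}^2\big).
$$
\end{lem}
\begin{proof}
If $\rho\le1$ at this point, then $|u|P\le|u|\rho^\theta\le u^2/H$, and
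we use (\ref{crude}). Otherwise, let $\varrho>1$ and $U\ge H$ be the
values of $\rho$ and $|u|$ there. Let $J$ be the component of
$\{|u|>U/2\}$ containing the point. Its mass is at most $8E/U^2$, so by
(\ref{vu}),
$$
\int_J|(\log\rho)_x|dx=\frac1\ep\int_J\rho|v-u|dx
\le\frac{8E}{\ep U}\le1 .
$$
Hence $\rho\ge\varrho/3$ on $J$ and $|J|\le24E/(\varrho U^2)$. Since
$U^2/4\le|J|\,\|u_x\|_{L^2}^2$, we get
$\varrho U^4\le96E\|u_x\|_{L^2}^2$. Finally,
$UP(\varrho)\le\varrho U^3/H^2\le\varrho U^4/H$.
\end{proof}

\section{A pointwise inequality}\label{sec4}
Fix $\delta_*>0$. Throughout this section,
\begin{equation}\label{range}
\delta_*\le\delta\le\ep^{-a},\quad \kappa=\frac{\delta}{4E},\quad
\Lambda=\frac{\lambda}{\ep\kappa},\quad
\ell+\frac\delta4\le M\le\ell+2\delta,\quad 0\le\Theta\le E .
\end{equation}
The symbol $o(1)$ denotes a quantity that tends to zero with $\ep$, at
a rate depending only on $\gamma,a,E,\delta_*$. ``Small $\ep$'' has the
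same dependence. Since $\Lambda\ge c_E\ep^{a-1}$ and $a<1/5$,
\begin{equation}\label{X}
X^4/\Lambda=o(1),\qquad\textrm{where } X=M+\Gamma .
\end{equation}

We first choose the corrector. Let $\delta_1=\min\{\delta,1\}$ and
$k=k_0\delta_1^2$, where $k_0\le1/(8\gamma)$ is fixed in Lemma
\ref{lem41}. Thus $k\delta=k_0g(\delta)$. Let $\chi$ be the $C^1$
function with $\chi(z)=0$ for $z\le-1$, $\chi(z)=(z+1)^2/4$ for
$|z|\le1$, and $\chi(z)=z$ for $z\ge1$. Define
$$
j(\beta)=k\chi\Big(\frac{P(r)-\bar P+k}{k}\Big),\quad
q(\beta)=j+\bar P-P(r),\quad I(\beta)=\int_{\beta_1}^\beta q\,d\beta',
$$
where $\exp(\lambda\beta_1)=S_1:=\ep/\Gamma^2$. These functions satisfy
\begin{equation}\label{jq}
\begin{array}{c}
j=0\ \textrm{ if } r^\gamma\le\frac12,\qquad
j\le k\ \textrm{ if } r\le1,\qquad q=k\ \textrm{ if } r\ge1,\\[1mm]
k\le q\le2,\qquad 0\le j,\,j'\le Cr^\gamma .
\end{array}
\end{equation}
We set
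\begin{gather}
K=j\tanh L-I+\Theta/\Gamma,\label{K}\\
\tilde j=j/\cosh^2L,\qquad b=j'\tanh L-2\tilde j,\qquad
A=[P]+j-\tilde j-b,\nonumber
\end{gather}
so that $|A|+|b|\le Cn^\gamma$. In Section \ref{sec5}, the terms of
(\ref{Neq}) that carry the factor $\kappa$ will lead to
\begin{equation}\label{Sigma}
\Sigma=\rho uA+\Sigma_1,\quad
\Sigma_1=(q-b)(\rho M-W)+\Big(S+\frac\ep\Gamma\Big)e(\rho)
-\frac{\rho j^2}{2S}+\frac{\lambda[P]}{s}K .
\end{equation}
On the zero set of $Q$ we have $\rho=r$ and $u=\varphi(r)-M$. There
$\Sigma$ is at least
$$
\Phi(r)=qr\big(M-\varphi(r)\big)+Se(r)-\frac{j^2}{2s}.
$$

\begin{lem}\label{lem41}
For a suitable $k_0=k_0(\gamma)$ and all $r>0$,
$$
\Phi(r)\ge c\,g(\delta)\,r+c\,\delta_1^3\,r^{2\gamma}/s .
$$
\end{lem}
\begin{proof}
Let $R_0=r^{2\gamma}/s$. If $r\le1$, then $M-\varphi(r)\ge\delta/4$,
and $S\ge1/2$ wherever $j\ne0$. So
$\Phi\ge kr\delta/4-k^2r\ge kr\delta/8$. This suffices, since
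$R_0\le r$.

Let $r\ge1$, $z=1-1/r$ and $\pi=P(r)-\bar P$. Then $j=\pi+k$ and
$$
\Phi\ge\frac{kr\delta}{4}-\frac{k^2}{2s}
+\frac{2r^\gamma e(r)-\pi^2}{2s}
-k\Big(r\big(\varphi(r)-\varphi(1)\big)+\frac\pi s\Big).
$$
Using $re'-e=\pi$, we find
$\frac{d}{dr}(2r^\gamma e-\pi^2)=2(\gamma+1)r^{\gamma-1}e$. Hence
$2r^\gamma e-\pi^2\ge cz^3r^{2\gamma}$, and
$$
\Phi\ge kr\delta/8+(cz^3-Ckz)R_0,
$$
with $c,C$ independent of $k_0$. If $cz^2\ge2Ck$, the last term is at
least a fixed multiple of $k^{3/2}R_0$. Otherwise $z\le C\sqrt k$. Then,
for small $k_0$, we have $r\le2$ and $R_0\le Cr$, and the last term is
at least $-Ck^{3/2}r\ge-kr\delta/16$. The lemma follows in both cases.
\end{proof}

\begin{prop}\label{prop41}
There are constants $c_1,c_2>0$, depending only on $\gamma$, such that
the following holds for small $\ep$, with $H=c_2\Lambda^{1+\theta}$.
Under (\ref{range}), for all $\rho,r>0$ and $u\in\R$,
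$$
\Lambda Q+\Sigma\ge c_1g(\delta)\rho-C\rho F,\qquad
F=|u|P\,\mathbf 1_{\{|u|\ge H\rho^\theta\}} .
$$
\end{prop}
\begin{proof}
We first eliminate $u$. Write $u=y+u_*$ with $u_*=[h]/s+\ell s-M$, and
let
$$
\Sigma_2=\rho uA+\Lambda\rho Sy^2+\tfrac12\Lambda Q_0,
\quad\textrm{so that}\quad
\Lambda Q+\Sigma=\Sigma_1+\Sigma_2+\tfrac12\Lambda Q_0 .
$$
We claim that
\begin{equation}\label{S2}
\Sigma_2\ge\left\{\begin{array}{ll}
\rho u_*A-CR/\Lambda,& d\le1/2,\\
-C\rho Mn^\gamma-C\rho F,& d>1/2.
\end{array}\right.
\end{equation}
Indeed,
$\rho yA+\Lambda\rho Sy^2\ge-\rho A^2/(4\Lambda S)
\ge-C\rho R/(\Lambda r)$, which gives the first line. If $d>1/2$ and
$\rho\le\Lambda r$, this loss is at most $CR$, and
$|\rho u_*A|\le CR+C\rho Mn^\gamma$. The terms $CR$ are absorbed by
$\Lambda Q_0/2\ge c\Lambda R$. If $\rho>\Lambda r$, then
$s\le\Lambda^{-\theta}\rho^\theta$, so
$\Lambda Q_0/2\ge c\Lambda^{1+\theta}\rho^\theta\cdot\rho P$. For a
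suitable $c_2$, this dominates $|\rho uA|\le C|u|\rho P$ whenever
$|u|<H\rho^\theta$. Thus (\ref{S2}) holds.

We now distinguish three cases. The small constant $n_0=n_0(\gamma)$ is
fixed in the first one.

\medskip\noindent\emph{Case 1: $n\le n_0$.}
For small $n_0$ we have $j=b=0$, $A=[P]$,
$1/(2\gamma)\le q\le1/\gamma$, and $e(\rho)-q/\gamma\ge c$. The last
bound holds because $e(0)=1/\gamma>1/\gamma^2$. We have $[P][h]\ge0$
and $\ell s\le M$, and also $R\le C\rho$ if $d\le1/2$. Therefore
(\ref{S2}) gives
\begin{equation}\label{c1a}
\Sigma_2\ge-Cn_0^\gamma\rho M-o(1)\rho-C\rho F .
\end{equation}
Since $[P]/s=P/s-S/\gamma$, for small $\ep$ we have
\begin{equation}\label{c1b}
\Sigma_1\ge q\rho M
+S\Big(e(\rho)-\frac q\gamma-\frac{\lambda E}{\gamma\Gamma}\Big)+Y
\ge\frac{\rho M}{2\gamma}+Y,
\end{equation}
where
$$
Y=\frac\ep\Gamma e(\rho)-(\ell+1)q\frac Ps-\frac{\lambda[P]}{s}I .
$$
Let us show that
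\begin{equation}\label{c1c}
Y+\tfrac12\Lambda Q_0\ge-Cn_0^\theta\rho-o(1)\rho .
\end{equation}

If $\beta\le\beta_1$, then $I\le0$ and
$S|I|\le S(\beta_1-\beta)\le S_1=\ep/\Gamma^2$. So
$Y\ge(\lambda|I|-(\ell+1)q)P/s$ for small $\ep$. This is nonnegative
when $\beta_1-\beta$ exceeds a constant depending on $\gamma$. We may
therefore assume $S\ge cS_1$. For $\beta\ge\beta_1$ we have
$0\le I\le C\Gamma$. So in all remaining cases,
$$
Y\ge-CP/s-C\Gamma[P]_+/s\ge-Cn_0^\theta\rho-C\Gamma[P]_+/s .
$$
Here we used $P/s\le C\rho^{1+\theta}$ for $\rho\le2r$, and $P\le C[P]$
for $\rho\ge2r$.

It remains to control $\Gamma[P]/s\le C\Gamma dP/s$ when $\rho>r$. If
$P/s\le\rho/\Gamma^2$, it is $o(1)\rho$. Otherwise
$\rho^{\gamma-1}\ge s/\Gamma^2$, and hence
$$
P\ge c\,\Gamma^{-2\gamma/(\gamma-1)}S^{\gamma/\lambda}
\ge c\,\Gamma^{-C}\ep^{\gamma/\lambda}.
$$
As $a<1/\lambda$, this implies $\Gamma^4/(\Lambda P)=o(1)$. By
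(\ref{Q0}),
$$
\tfrac12\Lambda Q_0-C\Gamma d\,\frac Ps
\ge\big(c\Lambda Pd^4-C\Gamma d\big)\frac Ps .
$$
The right side is nonnegative if $d>1/2$. If $d\le1/2$, Young's
inequality bounds it below by
$-C(\Gamma^4/(\Lambda P))^{1/3}P/s\ge-o(1)\rho$. This proves
(\ref{c1c}).

The constants in (\ref{c1a})-(\ref{c1c}) do not depend on $n_0$, and
$M\ge\ell$. Choosing first $n_0$ and then $\ep$ small, we conclude that
$$
\Lambda Q+\Sigma\ge\frac{\rho M}{4\gamma}-C\rho F
\ge\frac{g(\delta)\rho}{16\gamma}-C\rho F .
$$

\medskip\noindent\emph{Case 2: $n>n_0$ and $d>1/2$.}
Whenever $n>n_0$, we have
\begin{equation}\label{big}
\rho+\rho n^\gamma\le CR,\qquad |q-b|\le Cn^\gamma,\qquad
W\le\frac{Cn^\gamma}{s},\qquad \frac{\rho j^2}{S}\le CR .
\end{equation}
If $\beta\ge\beta_1$, then $|K|\le C\Gamma n^\gamma$. If
$\beta<\beta_1$, then $r<n_0<\rho$, $j=0$ and $K\ge0$, so
$[P]K\ge0$. Thus $\Sigma_1\ge-CXR$. By (\ref{Q0}), (\ref{S2}) and
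(\ref{X}),
$$
\Lambda Q+\Sigma\ge(c\Lambda-CX)R-C\rho F\ge g(\delta)\rho-C\rho F,
$$
where we also used $g(\delta)\le4X$.

\medskip\noindent\emph{Case 3: $n>n_0$ and $d\le1/2$.}
Now $r\ge n_0/2$ and $r/2\le\rho\le2r$, so $R$ is comparable to
$r^{2\gamma}/s$. Fix $r,M,\Theta$ and regard
$G=\rho u_*A+\Sigma_1$ as a function of $\rho\in[r/2,2r]$. At $\rho=r$
we have $A=-b$, $u_*=\varphi(r)-M$ and $W=r\varphi(r)$. Hence
$G(r)\ge\Phi(r)$. On this interval,
$$
|u_*|\le CXs,\quad |A|+|q-b|+|[P]|+e(\rho)\le Cr^\gamma,\quad
W\le CS,\quad |K|\le C\Gamma r^\gamma,
$$
and the same bounds hold after applying $\rho\partial_\rho$ to each of
these functions. Since $Sr^\gamma=r^{2\gamma}/s$, we get
$|\rho\,G'(\rho)|\le CXR$. Therefore $G(\rho)\ge\Phi(r)-CXdR$. Using
(\ref{S2}), (\ref{Q0}), Young's inequality and (\ref{X}), we obtain
$$
\Lambda Q+\Sigma\ge\Phi(r)+\Big(c\Lambda d^4-CXd-\frac C\Lambda\Big)R
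\ge\Phi(r)-o(1)R .
$$
Since $\delta\ge\delta_*$, Lemma \ref{lem41} shows that this is at
least $c\,g(\delta)\rho$ for small $\ep$.
\end{proof}

\section{Decay rate estimates}\label{sec5}
\noindent\textbf{Claim 1}: Assume (A1), fix $\delta_*>0$, and let $\ep$
be small. If $\delta_*\le\delta\le\ep^{-a}$ and the solution is
$(\ell+\delta)$-confined at time $t_0$, then it is
$(\ell+\delta/2)$-confined at some time
$t_1\le t_0+8E/(c_1g(\delta))$.

\begin{proof}
Take $\kappa$, $\Lambda$, $H$ and $K$ from Section \ref{sec4}. The
condition $a<(\gamma-1)/(\gamma+1)$ means $(1-a)(1+\theta)>1$, so
$1/(\ep H)=o(1)$. By Proposition \ref{prop41} and Lemma \ref{lem34},
along the solution we have
\begin{equation}\label{gain}
\Lambda Q+\Sigma\ge\rho\big(c_1g(\delta)-f(t)\big),\qquad
f(t)=\frac{C_E}{H}\big(1+\|u_x(\cdot,t)\|_{L^2}^2\big),
\end{equation}
for every $\beta$ and every $M$ in the range (\ref{range}). By
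(\ref{en}), for small $\ep$,
$$
\int_{t_0}^tf\,dt'\le\tfrac12c_1g(\delta)(t-t_0)+E .
$$
Define
$$
\mu(t)=\delta-\kappa\int_{t_0}^t\big(c_1g(\delta)-f\big)dt',\qquad
M(x,t)=\ell+\mu(t)+\kappa\big(E-\Theta(x,t)\big).
$$
Since $\kappa E=\delta/4$, we have
$$
\mu(t)\le\frac{5\delta}{4}-\frac{c_1g(\delta)\,\delta}{8E}(t-t_0).
$$
So $\mu$ first reaches $\delta/4$ at a time
$t_1\le t_0+8E/(c_1g(\delta))$. On $[t_0,t_1]$, the function $M$
satisfies (\ref{range}) and $M\le1/\ep$. Moreover,
\begin{equation}\label{ends}
M(\cdot,t_0)\ge\ell+\delta,\qquad M(\cdot,t_1)\le\ell+\delta/2 .
\end{equation}

We solve (\ref{ode}) with this $M$, starting from the function $\beta$
given by the confinement at $t_0$. As $N$ increases with $M$,
(\ref{ends}) gives $N(\cdot,t_0)\ge0$. By (\ref{Th}),
$$
\rho DM-SM_x\ge\rho\mu'+\kappa\big(\rho u(P-\bar P)+S\eta\big).
$$
Using $\ep\rho_x/\rho=\rho(v-u)$ and $\ep\beta_x=N+W-\rho(M+u)$, we get
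from (\ref{K})
$$
\ep\partial_xK=\tilde j\rho(v-u)+(b-q)\big(N+W-\rho M-\rho u\big)
+\frac\ep\Gamma\eta .
$$
We insert both relations into (\ref{Neq}). The coefficient of
$\kappa\rho u$ is $P-\bar P-\tilde j+q-b=A$. The variable $v$ is
removed by $\eta\ge e(\rho)$ and
$$
S\eta+\tilde j\rho v\ge Se(\rho)-\frac{\rho\tilde j^2}{2S}
\ge Se(\rho)-\frac{\rho j^2}{2S}.
$$
With (\ref{Sigma}) and (\ref{gain}), we arrive at
$$
DN+\Big(u_x+\frac\lambda\ep S\xi+\kappa(q-b)\Big)N
\ge\rho\mu'+\kappa(\Lambda Q+\Sigma)\ge0 .
$$
By Lemma \ref{lem33}, $\beta$ stays bounded and $N\ge0$ up to $t_1$.
The claim now follows from (\ref{ends}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
At $t=0$ choose $r=\rho_0$. Then
$$
N=\rho_0\big(M+\tfrac12(u_0+v_0)-\varphi(\rho_0)\big),
$$
so the solution is $(\ell+\ep^{-a})$-confined by (A2). Apply Claim 1,
with $\delta_*=\delta$, to each of the numbers $2^{-i}\ep^{-a}$ that
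exceed $\delta$, in decreasing order. Since $g(2z)\ge2g(z)$, the total
time used is at most $C_0E/g(\delta)$, where $C_0=16/c_1$. By Lemma
\ref{lem33}, the solution is $(\ell+\delta)$-confined for all
$t\ge C_0E/g(\delta)$. At such a time, (\ref{Q0}) gives
$$
\rho\big(\varphi(\rho)-u-\ell-\delta\big)\le\ep\beta_x .
$$
Integrating over $J$ and using Lemma \ref{lem32}, we obtain
(\ref{main1}) with $-\int_J\rho u\,dx$ as its first term. The
reflection $(x,u)\to(-x,-u)$ preserves (\ref{NS}) and (A1)-(A2), and it
gives the other sign.
\end{proof}

\section{The inviscid limit}\label{sec6}
\begin{proof}[Proof of Theorem \ref{thm2}]
By (\ref{en}), $\rho^\ep$ is bounded in $L^\gamma_{loc}$ and
$\rho^\ep u^\ep$ is bounded in $L^{2\gamma/(\gamma+1)}_{loc}$. So the
convergence holds weakly in these spaces. Fix $\delta>0$ and a
rectangle $B\subset\{t\ge C_0E/g(\delta)\}$. We integrate (\ref{main1})
in time and let $\ep\to0$. The function $\rho\varphi(\rho)$ is convex,
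so weak lower semicontinuity yields
$$
\Big|\iint_Bm\,dxdt\Big|+\iint_B\rho\varphi(\rho)\,dxdt
\le(\varphi(1)+\delta)\iint_B\rho\,dxdt .
$$
Shrinking $B$ to a Lebesgue point, we get
$|m|+\rho\varphi(\rho)\le(\varphi(1)+\delta)\rho$ a.e.\ in
$\{t>C_0E/g(\delta)\}$. Finally, let $\delta$ run through the positive
rationals, and note that $g^{-1}(z)=\max\{z,z^{1/3}\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the main theorem of \cite{CP}. Suppose that the data are smooth
with $\inf\rho_0^\ep>0$, that the three quantities
$$
\mathcal E[\rho_0^\ep,u_0^\ep],\qquad
\ep^2\int_\R\frac{|\partial_x\rho^\ep_0|^2}{(\rho_0^\ep)^3}dx,\qquad
\int_\R\rho_0^\ep|u_0^\ep|dx
$$
are bounded uniformly in $\ep$, and that
$(\rho_0^\ep,\rho_0^\ep u_0^\ep)\to(\rho_0,\rho_0u_0)$ in the sense of
distributions. Then, for every $\gamma>1$, a subsequence of
$(\rho^\ep,\rho^\ep u^\ep)$ converges a.e.\ to a finite-energy entropy
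solution of (\ref{Euler}) with these limiting data.

To construct such data, replace $(\rho_0,\rho_0u_0)$ by $(1,0)$ outside
$[-i,i]$ and mollify at the scale $1/i$. Then take the convex
combination with $(1,0)$ in which $(1,0)$ has the weight $1/i$. The
energy density is convex in $(\rho,m)$, so these operations increase
neither $\mathcal E$ nor $\|m\|_{L^1}$. The resulting data are smooth,
have density at least $1/i$, and equal $(1,0)$ outside a compact set.
For fixed $i$, the function $v-u$ is $O(\ep)$ and has compact support.
Hence, if $i=i(\ep)\to\infty$ slowly enough, (A1)-(A2) hold with
$E=2\mathcal E[\rho_0,u_0]$. By (\ref{vu}), the hypotheses of \cite{CP}
hold as well. The a.e.\ limit is also a limit in the sense of
distributions, by (\ref{en}), and Theorem \ref{thm2} applies to it.
\end{proof}

\end{document}
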